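\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[left=1.5in,right=1.5in,top=1in,bottom=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{quest}{Question}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\fr}{fr}
\newcommand{\cato}{\operatorname{CAT}(0)}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}

\begin{document}
\title{\Large Relatively cubulated groups with linear peripheral subgroups are linear}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a relatively hyperbolic group acting relatively geometrically on a CAT(0) cube complex is linear whenever its peripheral subgroups are, and in the same characteristic. It follows that the mapping torus of a fully irreducible, atoroidal automorphism of a free product is linear exactly when the mapping tori of the factors are, and that $C'(1/6)$ quotients of free products of linear groups are linear. The proof uses algebraic $K$-theory to extend a representation from a peripheral subgroup.
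\end{abstract}

Let $H=\langle a,b\rangle$ be the integral Heisenberg group, and let $\Theta$ be the automorphism of $H*\langle s\rangle$ given by
\[
\Theta\begin{dcases} a\mapsto a\\ b\mapsto b\\ s\mapsto a^{-1}sa.\end{dcases}
\]
It conjugates each free factor and grows linearly. When the factors are all infinite cyclic, or all copies of one finite group, Lyman \cite{Lyman} shows that polynomially-growing automorphisms of this kind have virtually $\cato$ mapping tori. With other factors things can go wrong: the group $H*\langle s\rangle$ is linear, but the mapping torus of $\Theta$ is not. We show that at the other extreme of growth, linearity is never lost.

\begin{thm}\label{tori}
Let $W=H_1*\dots*H_k*F_r$ be finitely generated and torsion-free, with each $H_i$ nontrivial and $k+r\ge3$. Let $\Phi$ be an automorphism which preserves the conjugacy class of each $H_i$ and is fully irreducible and atoroidal relative to the $H_i$. Then $W\rtimes_\Phi\Z$ is linear in characteristic $p\ge 0$ if and only if each mapping torus $H_i\rtimes\Z$ is.
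\end{thm}

Here \emph{fully irreducible} means that no positive power of $\Phi$ preserves a larger proper free factor system, and \emph{atoroidal} means that every nontrivial periodic conjugacy class meets some $H_i$. If $\Phi$ restricts to a conjugation on each factor, as in Lyman's examples, the condition is just that the $H_i$ be linear.

Theorem~\ref{tori} is a special case of our main result. Let $G$ be hyperbolic relative to a finite collection $\mathcal P$ of subgroups, with $G$ and the members of $\mathcal P$ finitely generated. Following Einstein and Groves \cite{EG1}, an action of $G$ on a cube complex is \emph{relatively geometric} if it is cocompact, each member of $\mathcal P$ fixes a point, and each cube stabilizer is either finite or conjugate to a finite-index subgroup of a member of $\mathcal P$.

\begin{thm}\label{main}
Suppose that $(G,\mathcal P)$ is relatively hyperbolic and acts relatively geometrically on a $\cato$ cube complex. If every member of $\mathcal P$ is linear in characteristic $p\ge0$, then so is $G$. If every member of $\mathcal P$ embeds in a group of the form $\GL_n(\Z[x_1,\dots,x_d])$, then so does $G$.
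\end{thm}

\begin{cor}\label{quotients}
Let $H_1,\dots,H_k$ be infinite, finitely generated groups that are linear in characteristic $p\ge0$. The following groups are linear in characteristic $p$.
\begin{enumerate}
\item Every quotient of $H_1*\dots*H_k$ by finitely many relators satisfying the $C'(1/6)$ condition over the free product.
\item Every group obtained from $\pi_1M$, where $M$ is an orientable finite-volume hyperbolic $3$-manifold with $k$ cusps, by amalgamating the $i$th cusp group with a $\Z^2$ subgroup of $H_i$ for each $i$.
\end{enumerate}
\end{cor}

When $\mathcal P$ is empty, Theorem~\ref{main} is the linearity of cubulated hyperbolic groups, which comes from the work of Agol \cite{Agol} and Haglund--Wise \cite{HW}. Oreg\'on-Reyes \cite{Reyes} and Groves--Manning \cite{GM2} extended Agol's theorem to relatively hyperbolic groups acting properly on cube complexes, with compatibly virtually special peripheral subgroups. Martin and Steenbock \cite{MS} cubulated $C'(1/6)$ quotients of free products of cubulated groups. Those results need the peripheral subgroups to be cubulated. Ours may be nilpotent or have property (T), and then $G$ is not virtually special. The closest earlier result in this generality is due to Einstein and Groves \cite{EG2}, who proved that $G$ is residually finite if its peripheral subgroups are. The condition on cube stabilizers matters: Canary, Stover and Tsouvalas \cite{CST} built nonlinear hyperbolic groups by amalgamating linear ones along cyclic subgroups.

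The characteristic is relevant to the $\cato$ question. Gersten's free-by-cyclic group \cite{Gersten} has no proper semi-simple action on a $\cato$ space. Button showed that it is not linear in positive characteristic \cite{Button1}, while Wise recently embedded it in $\SL_6(\Z[x])$ \cite{Wise}. A finitely generated linear group in positive characteristic always has such an action \cite{Button2}, so for $p>0$ all the groups above have one. We do not obtain cocompact actions, and we prove nothing about the thick mapping tori themselves. Two questions suggest themselves.

\begin{quest}
If the peripheral subgroups in Theorem~\ref{main} are linear over $\Z$, is $G$?
\end{quest}

\begin{quest}
Is the mapping torus of an arbitrary automorphism of a free product linear whenever the mapping tori of its subgroups of polynomial growth are?
\end{quest}

The faithful representation of $G$ is obtained by bending another one along all the hyperplanes at once. The difficulty is to find a representation to start from, since it must already be faithful on the peripheral subgroups. We regard a representation of a peripheral subgroup as a flat bundle near its fixed set and try to extend the bundle over a finite cover of the quotient complex. There are obstructions in algebraic $K$-theory, but they vanish for a suitable faithful representation. Volodin's model of $K$-theory then makes the transition matrices locally triangular, and locally triangular bundles can be extended one hyperplane at a time.

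In Section~\ref{examples} we treat $\Theta$, give the bending construction, and show in an example where $K$-theory enters. The theorems are proved in Section~\ref{proofs}, which needs only Section~\ref{bendingsec}.

\section{A Non-Example, the Construction and an Example}\label{examples}

\subsection{A Polynomially-Growing non-Example}

The following argument is in the spirit of Formanek and Procesi \cite{FP}. The mapping torus of $\Theta$ is
\[
(H\times\langle t\rangle)*_{\langle u\rangle}(\langle u\rangle\times\langle s\rangle),\qquad u=at.
\]
Suppose that it is a subgroup of $\GL_n(\C)$. The Zariski closure of $H\times\langle t\rangle$ is $2$-step nilpotent, so its identity component is the product of a torus and a unipotent group. Choose $m\ge1$ so that $u^m$ and $b^m$ lie in this component. Then $c=[u^m,b^m]=[a,b]^{m^2}$ is unipotent, and $\log c=[L,L']$, where $L$ and $L'$ are the logarithms of the unipotent parts of $u^m$ and $b^m$.

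Let $\mathcal Z$ be the algebra of matrices commuting with $u$. It contains $c$ and $s$. Every $y\in\mathcal Z$ commutes with $L$, so $\operatorname{tr}(y\log c)=0$. Hence $\log c$ lies in the radical of $\mathcal Z$, and $c$ and $scs^{-1}$ generate a nilpotent group. But in $H*\langle s\rangle$ they generate a free group of rank two. So the mapping torus is not linear in characteristic zero. In positive characteristic $H$ itself is not linear.

\subsection{Bending Along Hyperplanes}\label{bendingsec}

From now on $\Bbbk$ is one of $\Z$, $\Q$ and $\mathbb F_p$, and $A$ is a polynomial ring over $\Bbbk$ in finitely many variables, to which we add variables as needed. All modules are free of finite rank over $A$.

Let a group $G$ act on a $\cato$ cube complex $X$. Two hyperplanes \emph{osculate} if they are distinct, do not cross, and are dual to edges with a common vertex. A \emph{pairing} for $G$ is a function on ordered pairs of hyperplanes of the form
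\[ b(h,h')=f_h(v_{h'}), \]
where $V$ is a representation of $G$ and the maps $h\mapsto v_h\in V$ and $h\mapsto f_h\in V^*$ are equivariant. Linear combinations and products of pairings are pairings. So is any invariant function that factors through a finite quotient of the $G$-set of hyperplanes. A pairing is \emph{admissible} if it vanishes whenever $h$ and $h'$ are equal or cross.

The next lemma is proved by finding a leading coefficient. For amalgams this method is classical \cite{Shalen}, and it has recently been used for graphs of groups in \cite{Wise,WuYe}.

\begin{lem}\label{bending}
Suppose that $G$ has finitely many orbits of hyperplanes, that it preserves a choice of transverse orientations, and that no hyperplane crosses one of its translates. If some admissible pairing is nonzero on every osculating pair, then $G$ has a representation over a polynomial ring over $A$ whose kernel acts trivially on $X$.
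\end{lem}

\begin{proof}
Take a new variable for each orbit of hyperplanes, and write $x_h$ for the variable of $h$. Label an oriented edge dual to $h$ by the endomorphism $1\pm x_hv_hf_h$, with the sign given by the orientation. By admissibility, opposite edges have inverse labels, and the labels of crossing hyperplanes commute. So the product $R(p,q)$ of the labels along a path from $p$ to $q$ depends only on the vertices $p$ and $q$. Fix a vertex $o$. Since $R(gp,gq)=gR(p,q)g^{-1}$, the formula $\rho(g)=R(o,go)\,g$ defines a representation.

Set $\beta(h,h')=f_hR(p,p')v_{h'}$, where $p$ and $p'$ are vertices in the carriers of $h$ and $h'$. The labels on the carrier of $h$ fix $f_h$ and $v_h$, so this does not depend on $p$ and $p'$. We claim that $\beta(h,h')\neq0$ when $h$ and $h'$ are distinct and do not cross, and we induct on the number of hyperplanes separating them.

A shortest path between the carriers crosses exactly the separating hyperplanes. If there are none, then $h$ and $h'$ osculate and $\beta(h,h')=b(h,h')\neq0$. Otherwise, pick an orbit containing a separating hyperplane, and let $x$ be its variable. The separating hyperplanes in this orbit are disjoint; list them in order as $h_1,\dots,h_m$. The coefficient of $x^m$ in $\beta(h,h')$ is
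\[ \pm\,\beta(h,h_1)\,\beta(h_1,h_2)\dotsm\beta(h_m,h'), \]
which is nonzero by induction. This proves the claim.

If $\rho(g)=1$, then $R(p,gp)g=1$ for all $p$, so $\beta(h,gh)=f_h(v_h)=0$ for all $h$. Since $h$ and $gh$ do not cross, they are equal. Thus $g$ preserves every halfspace and acts trivially.
\end{proof}

\subsection{A Hyperbolic \texorpdfstring{$3$}{3}-Manifold}

Let $M$ be an orientable finite-volume hyperbolic $3$-manifold, let $P\cong\Z^2$ be a cusp group, and let $\psi\colon P\to\SL_n(\C)$ be a representation. The torus determines a class in $H_2(\SL(\C))=K_2(\C)$. Suppose that, after passing to a finite cover and adding a trivial summand, $\psi$ extends over $M$ with all other cusp groups acting trivially. The sum of the cusp tori is null-homologous, so the class of $\psi$ must have finite order.

This fails for the matrices $\operatorname{diag}(x,x^{-1},1)$ and $\operatorname{diag}(y,1,y^{-1})$ with $x$ and $y$ algebraically independent, whose class is the Steinberg symbol $\{x,y\}$. So the representation to be extended has to be chosen with care.

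\section{Proof of the Main Theorem}\label{proofs}

A finitely generated linear group over a field with prime field $\Bbbk$ embeds in some $\GL_n(A)$. Indeed, its entries lie in a finitely generated $\Bbbk$-domain, which we may take to be regular after inverting one element. This domain is finite over a polynomial ring by Noether normalization. Being Cohen--Macaulay, it is projective over that ring, and hence free by the Quillen--Suslin theorem. Now restrict scalars.

So for both parts of Theorem~\ref{main} we assume that each peripheral subgroup is linear over $A$, and we prove the same for $G$ after adding variables. Let $X$ be the cube complex, and discard the finite members of $\mathcal P$.

For a conjugate $P$ of a member of $\mathcal P$, let $C(P)$ be the union of the cubes whose stabilizers are commensurable with $P$. It is a finite convex subcomplex \cite[Section 3]{EG2}. Distinct conjugates give disjoint subcomplexes, since $\mathcal P$ is almost malnormal. By Malcev's theorem, each $P\in\mathcal P$ has finite-index normal subgroups $N_P$ which fix $C(P)$ pointwise and avoid any given finite set of nontrivial elements. Let $K$ be the normal closure of the $N_P$, and put $\Gamma=G/K$ and $\bar X=X/K$. For a suitable choice, the following hold.
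\begin{enumerate}
\item We have $K\cap P=N_P$, each finite cube stabilizer injects into $\Gamma$, and $\Gamma$ is hyperbolic \cite[Theorem 1.1]{Osin}.
\item The quotient $\bar X$ is a $\cato$ cube complex (\cite[Proposition 2.3]{EG1}, which rests on \cite{GM1}).
\end{enumerate}
Thus $\Gamma$ acts geometrically on $\bar X$. The stabilizer in $K$ of a point of $C(P)$ is $K\cap P$, and all other points have trivial stabilizer in $K$. Bars will denote images in $\bar X$. The map $C(P)\to\bar X$ is a local isometry, so it embeds $C(P)$ as a convex subcomplex.

We call a compact non-positively curved cube complex \emph{special} if its hyperplanes are two-sided, distinct oriented edges leaving a vertex are dual to distinct hyperplanes, and two edges leaving a vertex span a square whenever their hyperplanes cross. By \cite{Agol,HW,Minasyan}, quasiconvex subgroups of $\Gamma$ and products of two such subgroups are separable, and $\bar X/\Gamma_0$ is special for some torsion-free subgroup $\Gamma_0$ of finite index. Separability also gives the following.
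\begin{enumerate}
\item[$(*)$] Given a finite subcomplex of $\bar X$, there is a finite-index $\Gamma_1\le\Gamma_0$ such that the subcomplex embeds in $\bar X/\Gamma_1$, the hyperplanes meeting it have distinct images, and two of these images cross only if the hyperplanes do.
\end{enumerate}

Everything rests on the following lemma.

\begin{lem}\label{key}
Let $C=C(P)$ and $N=K\cap P$. Let $e_1$ and $e_2$ be edges at a vertex of $C$ which do not lie in $C$ and are either equal or span a square. Let $h_1$ and $h_2$ be their hyperplanes. There is a finite-index subgroup $G_1\le G$ containing $K$ and a representation of $G_1$ on a module $V\oplus V'$ such that
\begin{enumerate}
\item $N$ preserves $V$ and $V'$ and acts faithfully on $V$;
\item the stabilizers of $h_1$ and $h_2$ in $G_1$ preserve $V$ and $V'$ and act trivially on $V$.
\end{enumerate}
\end{lem}

We postpone its proof and first deduce the results of the introduction.

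\begin{proof}[Proof of Theorem~\ref{main}]
If no cube has finite stabilizer, then $X=C(P)$ and $G=P$ for some $P$. So assume that some cube has finite stabilizer.

\emph{Step One.} In the situation of Lemma~\ref{key}, we find finitely many admissible pairings for $G_1$ such that for each $n\in N\setminus\{1\}$, one of them is nonzero on $(h_1,nh_2)$.

Let $v$ and $f$ run over bases of $V$ and $V^*$, and extend $f$ by zero on $V'$. By the lemma, the formula
\[ b(gh_1,g'h_2)=f(g^{-1}g'v)-f(v)\qquad(g,g'\in G_1), \]
extended by zero to all other pairs, defines a pairing for $G_1$. It vanishes on the orbit of $(h_1,h_2)$, and for each $n\ne1$ some choice of $f$ and $v$ gives $b(h_1,nh_2)\neq0$.

Let $W_1$ and $W_2$ be the stabilizers of $\bar h_1$ and $\bar h_2$ in $\Gamma_1=G_1/K$. The $\gamma\in\Gamma_1$ for which $\bar h_1$ meets $\gamma\bar h_2$ form finitely many double cosets $W_1\gamma W_2$. Since $W_1W_2$ is separable, there is a finite-index normal subgroup $\Gamma_2$ of $\Gamma_1$ such that $W_1W_2\Gamma_2$ misses all of these except $W_1W_2$. Let $\chi$ be the indicator function of the set of pairs $(gh_1,g'h_2)$ for which $g^{-1}g'$ maps into $W_1W_2\Gamma_2$. It is a pairing, and $\chi(h_1,nh_2)=1$ for $n\in N$.

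We check that $\chi b$ is admissible. An equal or crossing pair on which $\chi=1$ maps to $(\bar h_1,\bar h_2)$ after translation by $G_1$. It suffices to show that it is then a $K$-translate of $(h_1,h_2)$. If $h_1=h_2$ this is clear, because crossing hyperplanes have distinct images. Otherwise the pair is dual to a square $\sigma$. Since $\bar h_1\cap\bar h_2$ is connected, a chain of cubes meeting it joins $\bar\sigma$ to the square spanned by $\bar e_1$ and $\bar e_2$. Lifting the chain shows that some $K$-translate of $\sigma$ is dual to $(h_1,h_2)$.

\emph{Step Two.} Let $G_0$ be the preimage of $\Gamma_0$ in $G$. Put $b_0(h,h')=1$ if the images of $h$ and $h'$ in $\bar X/\Gamma_0$ are distinct and do not cross, and $b_0(h,h')=0$ otherwise. This is an admissible pairing for $G_0$.

Suppose that $h$ and $h'$ osculate, through edges $e$ and $e'$ at a vertex $x$, and that $b_0(h,h')=0$. By specialness, $\bar e$ and $\bar e'$ are equal or span a square. So $e'=ne_2$, where $n\in K$ fixes $x$, and $e_2$ is equal to $e$ or spans a square with it. Since $e$ and $e'$ are distinct and span no square, $n$ fixes neither $e$ nor $e_2$. Hence $x$ lies in some $C(P)$, we have $1\ne n\in K\cap P$, and neither $e$ nor $e_2$ lies in $C(P)$. Thus $(h,h')$ is one of the pairs treated in Step One.

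\emph{Step Three.} There are finitely many $G$-orbits of triples $(x,e,e_2)$. Apply Step One to a representative of each. Let $b_1,\dots,b_r$ be the resulting pairings together with their finitely many $G$-translates. They are all pairings for one finite-index subgroup $G'\le G_0$. With new variables $y_i$, the admissible pairing $\sum_{i=0}^r y_ib_i$ is nonzero on every osculating pair. Since $\bar X/\Gamma_0$ is special, Lemma~\ref{bending} applies to $G'$. The resulting representation is faithful, because $G'$ meets the finite cube stabilizers trivially. The induced representation of $G$ is faithful as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tori}]
The mapping torus is hyperbolic relative to the $H_i\rtimes\Z$ by Dahmani--Li \cite{DL}, and it acts relatively geometrically on a $\cato$ cube complex by Dahmani--Krishna \cite[Theorem 1.1]{DK}. Their hypothesis that there are no twinned subgroups is automatic here \cite[Lemma 3.3]{DKM}. Apply Theorem~\ref{main}.
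\end{proof}

\begin{proof}[Proof of Corollary~\ref{quotients}]
The groups in (1) are hyperbolic relative to the $H_i$ and act relatively geometrically on $\cato$ cube complexes by Einstein--Ng \cite{EN}.

The groups in (2) are hyperbolic relative to the $H_i$ by \cite{Dahmani}. The closed quasi-Fuchsian surfaces of Cooper--Futer \cite{CF} give a relatively geometric action of $\pi_1M$ on a $\cato$ cube complex \cite{EG1}. Their groups contain no parabolics, so edge stabilizers are trivial and each cusp group is the stabilizer of a vertex. Gluing copies of this complex at those vertices, following the Bass--Serre tree, gives a relatively geometric action of the amalgam. In both cases Theorem~\ref{main} applies.
\end{proof}

The rest of the paper proves Lemma~\ref{key}.

\subsection{Triangular Frames}

For a strict partial order $<$ on $\{1,\dots,n\}$, let $T(<)\le\GL_n(A)$ consist of the matrices with ones on the diagonal whose off-diagonal entry $(i,j)$ vanishes unless $i<j$. The \emph{Volodin space} $\mathcal V\subset B\GL(A)$ is the union of the subcomplexes $BT(<)$, over all $n$ and all orders. We use three facts, for which \cite{Weibel} is a general reference.
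\begin{enumerate}
\item[(K1)] The space $\mathcal V$ is the homotopy fiber of $B\GL(A)\to B\GL(A)^+$ \cite{Suslin}.
\item[(K2)] The map $B\GL(\Bbbk)^+\to B\GL(A)^+$ is a homotopy equivalence \cite{Quillen}.
\item[(K3)] The involution $\iota$ induced by inverse transpose acts as $-1$ on $K_i(\Bbbk)\otimes\Q$ for all $i\ge1$.
\end{enumerate}
For $\Z$, the last fact follows from Borel's computation \cite{Borel}, as observed by Farrell and Hsiang \cite{FH}: the groups are detected by invariant forms of odd degree on $\SL_n(\mathbb R)/\mathrm{SO}(n)$, and $\iota$ is the Cartan involution. The groups $K_i(\mathbb F_p)$ are finite. By localization, $K_i(\Q)\otimes\Q=K_i(\Z)\otimes\Q$ for $i\ge2$, and on $K_1(\Q)=\Q^\times$ the involution is inversion.

\begin{lem}\label{volodin}
Let $N$ be a linear group over $A$, and let $\Lambda\subset BN$ be a finite connected subcomplex containing the basepoint. There is a faithful representation $\psi$ of $N$ over $A$ such that the induced map $\Lambda\to B\GL(A)$ is homotopic, fixing the basepoint, to a map into $\mathcal V$.
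\end{lem}

\begin{proof}
Each representation has a class in the abelian group $[\Lambda,B\GL(A)^+]$ of based homotopy classes, and direct sums go to sums. Let $\psi_1$ be faithful, and let $\psi_0$ be obtained from it by setting all variables to zero. By (K2) they have the same class $\xi$.

The group $[\Lambda,B\GL(A)^+]$ has a finite $\iota$-invariant filtration whose quotients are subquotients of the groups $H^i(\Lambda;K_i(\Bbbk))$. By (K3), the involution $\iota$ acts rationally as $-1$ on these quotients, and hence on the whole group. So $m(\xi+\iota\xi)=0$ for some $m\ge1$. This is the class of the faithful representation $\psi=(\psi_1\oplus\psi_0^*)^{\oplus m}$. Now apply (K1).
\end{proof}

\subsection{Flattening a Labeling}

Let $Y$ be a special cube complex. A \emph{labeling} assigns a module $L_x$ to each vertex and an isomorphism $\omega(e)\colon L_y\to L_x$ to each oriented edge $e$ from $x$ to $y$, with inverse labels on opposite edges. A square is \emph{flat} if the product of the labels around it is the identity. A labeling with all squares flat is a \emph{local system}, and a \emph{morphism} of local systems is a family of module maps commuting with the labels. A \emph{cocycle} from $(L,\omega)$ to $(L',\omega')$ is a family of maps $\kappa(e)\colon L_y\to L'_x$ for which
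\[ \begin{pmatrix}\omega'&\kappa\\0&\omega\end{pmatrix} \]
is a local system. Cocycles may be subtracted, composed with morphisms, and tensored with local systems.

For a set $\mathcal W$ of hyperplanes, let $Y_{\mathcal W}$ be the subcomplex consisting of all vertices and of the cubes whose hyperplanes all lie in $\mathcal W$. The next lemma is a linear form of the canonical completion and retraction of Haglund and Wise \cite{HW}.

\begin{lem}\label{completion}
Let $\mathcal W_0\subset\mathcal W$. Let $L$ and $L'$ be local systems on $Y_{\mathcal W_0}$ and $Y_{\mathcal W}$ respectively, and let $\kappa$ be a cocycle from $L$ to $L'$ over $Y_{\mathcal W_0}$. There are a local system $U$ on $Y$, a morphism $a\colon L\to U$ over $Y_{\mathcal W_0}$, and a cocycle $c$ from $U$ to $L'$ over $Y_{\mathcal W}$, with $ca=\kappa$ over $Y_{\mathcal W_0}$. Moreover, $c$ is nonzero only on edges whose hyperplane is dual to an edge where $\kappa$ is nonzero.
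\end{lem}

\begin{proof}
Given a local system $M$ on $Y_{\mathcal W}$, define an involution $\sigma_w$ of $\bigoplus_xM_x$ for each hyperplane $w$. If $w\in\mathcal W$, it exchanges the summands at the two ends of each edge dual to $w$, using the labels, and fixes the other summands. If $w\notin\mathcal W$, it is the identity. If $w,w'\in\mathcal W$ cross, then by specialness each component of $Y_{\{w,w'\}}$ is a vertex, an edge or a square, so $\sigma_w$ and $\sigma_{w'}$ commute. Labeling every edge dual to $w$ by $\sigma_w$ therefore gives a local system $\widehat M$ on $Y$. The inclusion of and the projection to the summand $M_x$ at each vertex $x$ are morphisms $i\colon M\to\widehat M$ and $p\colon\widehat M\to M$ over $Y_{\mathcal W}$, with $pi=1$.

Apply this to $L'$ to get $\widehat{L'}$, with morphisms $i'$ and $p'$. Apply it with $\mathcal W_0$ to $L$, to the restriction $L'_0$ of $L'$, and to their extension by $\kappa$. This gives a cocycle $\hat\kappa$ from $\widehat L$ to $\widehat{L'_0}$ over $Y$, supported on the required hyperplanes, with $p\hat\kappa i=\kappa$. Put
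\[ U=\widehat L\otimes\Hom(\widehat{L'_0},\widehat{L'}),\qquad a(v)=i(v)\otimes i'p. \]
Let $c$ be obtained by tensoring $\hat\kappa$ with the second factor and then composing with evaluation and with $p'$. Then $ca=p'i'p\hat\kappa i=\kappa$.
\end{proof}

Now let $S=\{s_1,\dots,s_m\}$ be a set of hyperplanes of $Y$, and let $d$ be the distance in the graph on $S$ in which crossing hyperplanes are adjacent. Let $B$ be a set of vertices such that each edge dual to $S$ has at most one endpoint in $B$, and each other edge has both or neither. Suppose we are given matrices $g_{st}\in\GL_n(A)$ for $d(s,t)\le4$, with $g_{st}g_{tu}=g_{su}$ whenever all three are defined.

We consider labelings with modules $A^n\oplus U_x$, and extend each $g_{st}$ by the identity. A square is \emph{$g$-flat} if the product around it becomes the identity after we insert $g_{st}$ wherever its boundary enters a vertex of $B$ across $s\in S$ and leaves that vertex across $t\in S$.

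\begin{prop}\label{flatten}
Suppose that there are strict partial orders $<_1,\dots,<_m$ on $\{1,\dots,n\}$ such that
\begin{enumerate}
\item[(i)] $g_{s_it}\in T(<_i)$ whenever $d(s_i,t)\le2$;
\item[(ii)] $<_j$ is contained in $<_i$ whenever $j<i$ and $d(s_i,s_j)\le3$.
\end{enumerate}
Then there are a local system $U$ on $Y$ and a labeling with modules $A^n\oplus U_x$ in which every square is $g$-flat. On edges not dual to $S$, the labeling is the direct sum of the trivial system $A^n$ and $U$. The same holds on the edges dual to $t\in S$ if $<_i$ is empty for every $i$ with $d(s_i,t)\le1$.
\end{prop}

\begin{proof}
At each stage we have finitely many local systems $U_\beta$ on $Y$, called \emph{blocks}, and a labeling $\omega$ of their direct sum whose diagonal entries are the labels of the blocks. Each block has a \emph{type} in $\{1,\dots,n\}$, and the blocks of each type are totally ordered. Write $\beta\prec_i\beta'$ if the types of $\beta$ and $\beta'$ are related by $<_i$, or if the types agree and $\beta$ comes first. A label is \emph{$i$-triangular} if its off-diagonal entry $(\beta,\beta')$ vanishes unless $\beta\prec_i\beta'$.

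We begin with one trivial block of rank one of each type, and diagonal labels. When a block is added, labels are extended diagonally unless we say otherwise, and this does not count as changing them. We perform $m$ steps, with the following properties.
\begin{itemize}
\item Step $i$ changes only labels dual to hyperplanes $t\in S$ with $d(s_i,t)\le1$, and leaves these $i$-triangular.
\item After Step $i$, every square is $g$-flat, except perhaps those with both hyperplanes in $S$ and at least one outside $\{s_1,\dots,s_i\}$.
\end{itemize}
The second property holds at the start, with $i=0$.

\emph{Preparing Step $i$.} Write $s=s_i$ and ${\prec}={\prec_i}$. If $d(s,t)\le2$, the labels dual to $t$ are $i$-triangular, by (ii) and the first property. For each such $t$, multiply the label of each edge dual to $t$ that leaves $B$ on the left by $g_{st}$. We undo this at the end of the step. By (i) the labels remain $i$-triangular.

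Let $\mathcal W$ consist of the hyperplanes not in $S$, together with those $s_j$ with $j\le i$ and $d(s,s_j)\le2$. We have $g_{st}^{-1}g_{su}=g_{tu}$, and $g_{st}$ commutes with diagonal labels. So for squares of $Y_{\mathcal W}$, the multiplication turns $g$-flatness into flatness. All these squares are therefore flat, except perhaps those dual to $s$ and an earlier $s_j$. Our task is to make the latter flat too.

Let $\mathcal W_0$ consist of the members of $\mathcal W$ that cross $s$. Orient the edges dual to $s$ consistently, and write $\epsilon_x$ for the one starting at $x$. By specialness, their initial vertices are the vertices of a union $Z$ of components of $Y_{\mathcal W_0}$. Each edge $e$ of $Z$, from $x$ to $y$, lies in a square with $\epsilon_x$, $\epsilon_y$ and a fourth edge $e^+$. Put
\[ \omega^+(e)=\omega(\epsilon_x)\,\omega(e^+)\,\omega(\epsilon_y)^{-1}. \]
Then $\omega$ and $\omega^+$ are $i$-triangular local systems on $Z$ with the same diagonal entries, and they agree on edges not dual to $S$. We need them to be equal.

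\emph{Repairing one column.} Call a block $\beta$ \emph{settled} if $\omega$ and $\omega^+$ agree in every column $\beta'\preceq\beta$. Let $\beta$ be a minimal unsettled block, and let $L'$ be the sum of the blocks $\beta'\prec\beta$. The labels on $Y_{\mathcal W}$ preserve $L'$, and by minimality they make it a local system there. The $\beta$ column of $\omega^+-\omega$ is a difference of two cocycles, so it is a cocycle $\kappa$ from $U_\beta$ to $L'$ over $Z$. Extend it by zero to $Y_{\mathcal W_0}$, and let $U$, $a$ and $c$ be given by Lemma~\ref{completion}.

Add $U$ as a block of the same type as $\beta$, immediately before $\beta$, and put $c$ in its column. This changes only labels dual to those earlier $s_j$ that cross $s$. Any square with such a side, and whose other hyperplane is not a later member of $S$, lies in $Y_{\mathcal W}$. Since $c$ is a cocycle over $Y_{\mathcal W}$, these squares stay flat if they were flat, and $\omega$ and $\omega^+$ agree in the new column. On $L'\oplus U\oplus U_\beta$ over $Z$ we now have
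\[
\omega=\begin{pmatrix}\ell&c&q\\0&u&0\\0&0&u_\beta\end{pmatrix},\qquad
\omega^+=\begin{pmatrix}\ell&c&q+\kappa\\0&u&0\\0&0&u_\beta\end{pmatrix}.
\]

Next replace each $\omega(\epsilon_x)$ by $(1+a_x)\omega(\epsilon_x)$, where $a_x$ is extended by zero on the other blocks. The labels are still $i$-triangular, and $\omega^+(e)$ becomes $(1+a_x)\omega^+(e)(1-a_y)$. Since $a_xu_\beta=ua_y$ and $ca_y=\kappa$, the two displayed matrices become equal. The first of these identities also shows that nothing changes on edges of $Z$ not dual to $S$, where $\omega^+=\omega$ is diagonal. Only columns $\beta'\succeq\beta$ of $\omega^+$ are affected. So settled blocks stay settled, and $\beta$ and the new block are now settled.

The number of unsettled blocks has dropped. Repeating until there are none, and then undoing the multiplication by the $g_{st}$, completes Step $i$. After Step $m$ all squares are $g$-flat, and we let $U$ be the sum of the added blocks.

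Finally, if $<_i$ is empty then Step $i$ changes nothing. Indeed, by (ii) and induction no earlier Step $j$ with $d(s_i,s_j)\le3$ changed anything, and by (i) the matrices $g_{s_it}$ that we use are trivial. So the labels on $Y_{\mathcal W}$ are diagonal and every block is settled. This gives the last assertion.
\end{proof}

\subsection{Extending a Peripheral Representation}

\begin{proof}[Proof of Lemma~\ref{key}]
Give $X$ and $\bar X$ their $\cato$ metrics. Let $z$ be the center of the edge or square spanned by $\bar e_1$ and $\bar e_2$, and let $\Sigma=\bar h_1\cup\bar h_2$. This set is star-shaped about $z$, and it misses the convex subcomplex $\bar C$.

\emph{Step One: a flat bundle.} Let $O$ be the open $\frac13$-neighborhood of $C$. Its translates are equal or disjoint, and $O\setminus C\to\bar O\setminus\bar C$ is a principal $N$-bundle. Sliding along geodesics toward $\bar C$ shows that $\bar O\setminus\bar C\hookrightarrow\bar X\setminus\bar C$ is a homotopy equivalence. So the bundle extends over $\bar X\setminus\bar C$. Since $\Sigma$ is contractible, the bundle has a classifying map to $BN$ that sends $\Sigma$ to the basepoint.

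Let $\Omega$ be a metric sphere about $z$ large enough to enclose the $1$-neighborhood of $\bar C$. It is compact, so its image lies in a finite connected subcomplex $\Lambda\subset BN$ containing the basepoint. Take $\psi\colon N\to\GL_n(A)$ from Lemma~\ref{volodin}, adding a trivial summand so that the homotopy takes place in $B\GL_n(A)$. Let $\mathcal E$ be the associated local system on $\bar X\setminus\bar C$. It has a preferred parallel frame along $\Sigma$.

A point of $E\GL_n(A)$ determines, continuously and equivariantly, a finitely supported probability measure on $\GL_n(A)$, by its barycentric coordinates. So our map $\Omega\to\mathcal V$ assigns to each $y\in\Omega$, continuously, a finitely supported probability measure $\mu_y$ on the frames of $\mathcal E_y$. The frames in its support differ by elements of a single group $T(<)$. For $y\in\Sigma$ it is the point mass at the preferred frame.

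Let $\fr(y)$ be a frame of greatest weight for $\mu_y$. If $y'$ is close enough to $y$, then $\fr(y')$ is parallel to a frame in the support of $\mu_y$. For nearby points put $g(y,y')=\fr(y)^{-1}\fr(y')$, comparing the frames along the geodesic between them. By compactness there is $\delta>0$ such that, on each subset of $\Omega$ of diameter at most $\delta$,
\begin{itemize}
\item we have $g(y,y')g(y',y'')=g(y,y'')$;
\item all the $g(y,y')$ lie in one group $T(<)$;
\item all the $g(y,y')$ are trivial if the subset meets $\Sigma$.
\end{itemize}

\emph{Step Two: the hyperplanes.} Let $D=\dim\bar X$ and $\varepsilon=\delta/(4D+3)$. Cover $\Omega$ by finitely many closed sets of diameter at most $\varepsilon$, divided into families numbered $0,\dots,D$, so that the sets in each family are disjoint. (Take a fine triangulation of $\bar X$, and for family $j$ use the stars of the barycenters of $j$-simplices in the second barycentric subdivision.) Choose $\eta>0$ so that $8\eta$ is less than $\varepsilon$ and less than the distance between any two sets of one family.

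Let $\pi$ be radial projection to $\Omega$ from the region outside it. It maps points of $\Sigma$ to points of $\Sigma$, and radial transport identifies $\mathcal E$ with $\pi^*\mathcal E$. Suppose that a convex set misses the ball of radius $R-1$ about $z$. Since $\bar X$ is hyperbolic, the geodesics from $z$ to its points stay uniformly close until nearly time $R$. By convexity of the metric, its image under $\pi$ has diameter at most $\eta$ once $R$ is large. Fix such an $R$.

Let $B$ be a finite convex subcomplex containing the ball of radius $R$, and let $S$ be the set of hyperplanes dual to edges with exactly one endpoint in $B$. These hyperplanes miss $B$, so the carrier of each projects to a set of diameter at most $\eta$. For $s\in S$ pick $y_s\in\pi(s)$, taking $y_s\in\Sigma$ if $s$ meets $\Sigma$. The frame $\fr(y_s)$ determines, through $\pi$, a parallel frame $\fr_s$ of $\mathcal E$ on the carrier of $s$. On $s\cap\Sigma$ it is the preferred frame.

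If $d(s,t)\le4$, then $y_s$ and $y_t$ are within $8\eta$, and we put $g_{st}=g(y_s,y_t)$. When $s$ and $t$ cross, $\fr_s^{-1}\fr_t=g_{st}$ on the intersection of their carriers.

\emph{Step Three: the orders.} For each $s\in S$ choose a set $E_s$ of the cover containing $y_s$, and let $j(s)$ be the number of its family. Let $\Omega_s$ be the $(2j(s)+1)\varepsilon$-neighborhood of $E_s$ in $\Omega$. It has diameter at most $\delta$, so there is a smallest strict partial order $<_s$ such that $T(<_s)$ contains $g(y,y')$ for all $y,y'\in\Omega_s$. Enumerate $S$ so that $j(s)$ is nondecreasing.

Condition (i) of Proposition~\ref{flatten} holds because $y_t\in\Omega_s$ when $d(s,t)\le2$. For (ii), let $d(s,t)\le3$. If $j(t)=j(s)$, then $E_t=E_s$ by the choice of $\eta$. If $j(t)<j(s)$, then $E_t$ lies within $2\varepsilon$ of $E_s$. In both cases $\Omega_t\subset\Omega_s$, so $<_t$ is contained in $<_s$. Also, if $t$ meets $\Sigma$ and $d(s,t)\le1$, then $\Omega_s$ meets $\Sigma$, so $<_s$ is empty.

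\emph{Step Four: the representation.} Apply $(*)$ to the union of the cubes meeting $B$, and let $Y=\bar X/\Gamma_1$. We identify $B$, $\bar C$ and $S$ with their images in $Y$; the crossing graph of $S$ is unchanged. Proposition~\ref{flatten} gives a local system $U$ and a labeling of $Y$ in which every square is $g$-flat.

Define a local system $\mathcal F$ on $Y\setminus\bar C$ as follows. On $B\setminus\bar C$ it is $\mathcal E\oplus U$. On edges disjoint from $B$ it is given by the labeling. On an edge leaving $B$ across $s$ it is given by the labeling together with the identification $\fr_s$ of $A^n$ with $\mathcal E$. Since the frames $\fr_s$ are parallel and $\fr_s^{-1}\fr_t=g_{st}$, the $g$-flatness of the labeling says exactly that every square outside $B$ has trivial holonomy.

Let $G_1$ be the preimage of $\Gamma_1$ in $G$, and pull $\mathcal F$ back to $X\setminus G_1C$. The stabilizer of $C$ in $G_1$ is $N$, since $\Gamma_1$ is torsion-free. On $O\setminus C$ the pullback is constant, with $N$ acting by $\psi\oplus1$. It therefore extends to a $G_1$-equivariant local system on $X$. As $X$ is simply connected, we obtain a representation of $G_1$ on the fiber at the center of the edge or square spanned by $e_1$ and $e_2$. This fiber is $V\oplus V'$ with $V=\mathcal E_z$ and $V'=U_z$. The edge or square maps into $B$, so $N$ acts by $\psi$ on $V$ and trivially on $V'$. This is (1).

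For $i=1,2$, the image of $h_i$ in $Y$ meets $B$ only in $\bar h_i\cap B$, so it misses $\bar C$. Any member $t$ of $S$ that crosses it meets $\Sigma$ in $\bar X$. For such $t$, the frame $\fr_t$ agrees with the preferred frame, and the labels dual to $t$ are those of $A^n\oplus U$ by the last assertion of Proposition~\ref{flatten}. So along the image of $h_i$, the system $\mathcal F$ is the direct sum of $U$ and a trivial system, framed by the preferred frame inside $B$ and by the standard basis outside. The stabilizer of $h_i$ in $G_1$ acts by the holonomy of loops in this image, which gives (2).
\end{proof}

\end{document}
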